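\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gd}{\mathrm{gd}}
\newcommand{\dss}{\dim_{\mathrm{ss}}}

\title{Two-dimensional groups of arbitrary CAT(0) dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 2$ we construct a torsion-free CAT(0) group that has a finite $2$-dimensional classifying space and whose CAT(0) dimension is exactly $n$. The CAT(0) dimension of a CAT(0) group is therefore not bounded by any function of its geometric dimension. The lower bound comes from Helly's theorem, applied to almost fixed sets.
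\end{abstract}

\section{Introduction}
Let $G$ be a torsion-free discrete group. Its geometric dimension $\gd(G)$ is the least dimension of a $K(G,1)$-complex. One calls $G$ a CAT(0) group if it acts geometrically, i.e.\ properly and cocompactly by isometries, on a proper CAT(0) space. In such an action every element is semisimple, meaning that its displacement function attains a minimum \cite[II.6.10]{BH}. Following \cite{Bridson1}, the CAT(0) dimension $\dss(G)$ is the least dimension of a complete CAT(0) space on which $G$ acts properly by semisimple isometries. Some authors allow only geometric actions in this definition. Our results hold under both conventions.\\

If $G$ acts properly on a CAT(0) complex, then the quotient is a $K(G,1)$. It is natural to ask how many extra dimensions the curvature condition can cost. Brady and Crisp \cite{BC1} and Bridson \cite{Bridson1} found the first CAT(0) groups of geometric dimension $2$ and CAT(0) dimension $3$. Further examples are in \cite{Crisp} and \cite{BC2}, and a related phenomenon for Coxeter groups is in \cite{BLN}. These results leave open whether the CAT(0) dimension of a CAT(0) group is bounded in terms of its geometric dimension. As far as we know, no CAT(0) group of geometric dimension $2$ was known to need more than three dimensions. Jankiewicz \cite{Jank} obtained unbounded lower bounds for $2$-dimensional groups acting on CAT(0) \emph{cube complexes}, by an argument that depends on hyperplanes.

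In this paper we show that there is no bound.

\begin{theorem}\label{th: A}{\rm[Th.~\ref{th: main}]} For every $n\geq 2$ there is a compact non-positively curved piecewise Euclidean complex of dimension $n$ whose fundamental group $G_n$ has a finite $2$-dimensional classifying space and satisfies
\[ \gd(G_n)=2 \qquad \mbox{and} \qquad \dss(G_n)=n. \]
\end{theorem}

It follows that in dimension at least two, the two invariants can be prescribed independently, subject only to the expected inequality.

\begin{corollary}{\rm[Cor.~\ref{cor: pairs}]} For all integers $2\leq d\leq n$ there is a torsion-free CAT(0) group $G$ with $\gd(G)=d$ and $\dss(G)=n$.
\end{corollary}

The lower bound in Theorem \ref{th: A} is a consequence of the next result, which assumes neither properness nor semisimplicity.

\begin{theorem}{\rm[Th.~\ref{th: almost fixed}]} The group $G_n$ contains a free subgroup with basis $b_1,\ldots,b_n$ such that
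\[ \inf_{x\in X}\ \max_{1\leq i\leq n} d(x,b_ix)=0 \]
for every isometric action of $G_n$ on a complete CAT(0) space $X$ of dimension less than $n$.
\end{theorem}

Our lower bound has a parallel in the work of Degrijse and Mart\'{\i}nez-P\'erez \cite{DMP}. They detect the Bredon cohomological dimension of a group by the compactly supported cohomology of a fixed set relative to the smaller fixed sets inside it. For a non-positively curved simple complex of finite groups this test takes place in a single chamber. In particular, a class of degree $n$ on the chamber relative to its mirrors, the parts fixed by non-trivial local groups, forces dimension $n$.

A similar relative class appears here for almost fixed sets. Our mirrors carry elements of infinite order, which move them a short distance. The resulting group is a graph of free groups, so its cohomology does not see the relative class. In a CAT(0) space, however, almost fixed sets are convex, and the class can still be detected there. In dimension less than $n$ it cannot occur, and this makes the displacement of many long words small. That contradicts a growth inequality of Breuillard and Fujiwara \cite{BF}.

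The relative class gives a form of Helly's theorem, due for CAT(0) spaces to Kleiner \cite{Kleiner}. Helly's theorem has been applied to fixed sets by Farb \cite{Farb} and Bridson \cite{Bridson2}. The use of conjugacy relations to constrain displacements also goes back to earlier work, see \cite{Bridson1}.

\section{Displacement and dimension}
Throughout this section $X$ is a complete CAT(0) space. By $\dim X$ we mean the supremum of the covering dimensions of the compact subsets of $X$. This is at most the covering dimension of $X$, and it is the usual dimension when $X$ is a polyhedral complex. We refer to \cite{BH} for the basic properties of CAT(0) spaces.

We begin with a relative cohomology test. Its conclusion on $\dim X$ is the Helly theorem of \cite{Kleiner}, and we include a proof.

\begin{proposition}\label{prop: relative}
Let $m\geq 1$ and let $C_0,\ldots,C_m$ be convex subsets of $X$. Suppose that any $m$ of them have a common point and that $C_0\cap\cdots\cap C_m=\emptyset$. Then $X$ contains a compact pair $(P,A)$ whose \v{C}ech cohomology satisfies $\check{\mathrm H}^m(P,A;\Z)\neq 0$. In particular, $\dim X\geq m$.
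\end{proposition}
\begin{proof}
Let $\Delta$ be the standard $m$-simplex with barycentric coordinates $t_0,\ldots,t_m$ and facets $F_i=\{t_i=0\}$. For every proper subset $I\subsetneq\{0,\ldots,m\}$, the set $\bigcap_{i\in I}C_i$ is non-empty and convex, hence contractible. By induction over the faces of $\Delta$ we obtain a continuous map $f:\Delta\to X$ that sends $\bigcap_{i\in I}F_i$ into $\bigcap_{i\in I}C_i$ for every such $I$.

Put $P=f(\Delta)$, $A_i=f(F_i)$ and $A=\bigcup_i A_i$. The $A_i$ are compact and have empty intersection, so we can define
\[ g:P\to\Delta: \ y\mapsto \frac{\big(d(y,A_0),\ldots,d(y,A_m)\big)}{\sum_i d(y,A_i)}. \]
This map sends $A_i$ into $F_i$. Hence $g\circ f$ preserves every facet, and the linear homotopy from $g\circ f$ to the identity is a homotopy of maps of the pair $(\Delta,\partial\Delta)$. It follows that
\[ g^{\ast}:\mathrm H^m(\Delta,\partial\Delta;\Z)\to \check{\mathrm H}^m(P,A;\Z) \]
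is injective. The \v{C}ech cohomology of a compact metric pair vanishes above its covering dimension, so $\dim P\geq m$.
\end{proof}

Now let $G$ be a group acting on $X$ by isometries.

\begin{definition}\rm The joint displacement of a non-empty finite subset $S\subseteq G$ is
\[ \lambda(S)=\inf_{x\in X}\ \max_{s\in S}d(x,sx). \]
\end{definition}

Note that $\lambda(gSg^{-1})=\lambda(S)$ for all $g\in G$. By the triangle inequality,
\begin{equation}\label{eq: words}
\lambda(S')\leq k\,\lambda(S)
\end{equation}
whenever each element of $S'$ is a product of at most $k$ elements of $S\cup S^{-1}$.

\begin{corollary}\label{cor: helly}
If $\dim X<n$ and $|S|\geq n$, then
\[ \lambda(S)=\max\{\lambda(V) \ | \ V\subseteq S,\ |V|=n\}. \]
\end{corollary}
\begin{proof}
The right-hand side is at most $\lambda(S)$. Let $r$ be larger than the right-hand side, and put $C_s=\{x\in X \ | \ d(x,sx)<r\}$ for $s\in S$. These sets are convex, since displacement functions are convex \cite[II.6.2]{BH}, and any $n$ of them have a common point. If their total intersection were empty, a minimal subfamily with empty intersection would have $m+1$ members for some $m\geq n$. Proposition \ref{prop: relative} would then give $\dim X\geq n$. So the $C_s$ have a common point, and $\lambda(S)<r$.
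\end{proof}

Write $S^{\leq M}$ for the set of products of at most $M$ elements of $S$, including the empty product. The following inequality is due to Breuillard and Fujiwara \cite{BF}. We prove it in the form that we need.

\begin{lemma}\label{lemma: growth}
For every $M\geq 1$ one has $\lambda(S^{\leq M})\geq \frac{1}{2}\sqrt{M}\,\lambda(S)$.
\end{lemma}
\begin{proof}
For a non-empty finite set $O\subseteq X$, put $\phi_O(y)=\max_{p\in O}d(y,p)^2$. This function is minimal at the circumcentre $z$ of $O$ \cite[II.2.7]{BH}. Let $y\in X$, and let $z_t$ be the point at fraction $t$ of the way from $z$ to $y$. The CAT(0) inequality gives
\[ \phi_O(z)\leq\phi_O(z_t)\leq (1-t)\phi_O(z)+t\phi_O(y)-t(1-t)d(y,z)^2. \]
Subtracting $\phi_O(z)$, dividing by $t$ and letting $t\to 0$, we obtain
\begin{equation}\label{eq: centre}
\phi_O(y)\geq \phi_O(z)+d(y,z)^2 .
\end{equation}

Fix $x\in X$, and let $z_j$ and $r_j$ be the circumcentre and circumradius of $O_j=S^{\leq j}x$. For $s\in S\cup\{1\}$, the set $sO_j$ lies in $O_{j+1}$ and has circumcentre $sz_j$ and circumradius $r_j$. So (\ref{eq: centre}) yields
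\[ r_{j+1}^2\geq r_j^2+d(z_{j+1},sz_j)^2. \]
Using this for $s$ and for $1$, we get $d(z_j,sz_j)^2\leq 4(r_{j+1}^2-r_j^2)$ for all $s\in S$. Thus $\lambda(S)^2\leq 4(r_{j+1}^2-r_j^2)$. Summing over $0\leq j<M$ gives
\[ M\lambda(S)^2\leq 4r_M^2\leq 4\max_{g\in S^{\leq M}}d(x,gx)^2 . \]
Since $x$ was arbitrary, the lemma follows.
\end{proof}

\section{A chamber with mirrors}
From now on we fix $n\geq 2$. We will use the following gluing theorem \cite[II.11.13]{BH}. If $A$ and $Z$ are compact and non-positively curved, and both ends of $A\times[0,1]$ are attached to $Z$ by local isometries, then the result is non-positively curved. Here $Z$ need not be connected. Recall also that a local isometry between compact connected non-positively curved spaces is injective on fundamental groups, and lifts to an isometric embedding of universal covers \cite[II.4.14]{BH}.

\begin{definition}\rm A rose is a metric graph with one vertex and finitely many oriented loops, called petals. Let $Z$ be a connected non-positively curved space. We say that $g_1,\ldots,g_n\in\pi_1(Z)$ are carried by a rose with petal lengths $\ell_1,\ldots,\ell_n$ if there is a local isometry from that rose to $Z$ under which the $k$-th petal represents $g_k$ for every $k$. A single path from the base point to the image of the vertex must be used for all the petals.
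\end{definition}

Our goal in this section is a space in which any $n$ generators are carried by a small rose, while some short words in the generators are carried by a rose of prescribed size.

\begin{proposition}\label{prop: block}
Let $\ell_1,\ldots,\ell_n\geq 2n+2$ be real numbers. There is a compact non-positively curved piecewise Euclidean complex $Z$ of dimension $n$, homotopy equivalent to a rose, and a free basis $T$ of $\pi_1(Z)$ with $|T|=2n(n+1)$, such that
\begin{itemize}
\item[(a)] any $n$ distinct elements of $T$ are carried by a rose with all petals of length $1$;
\item[(b)] some words $w_1,\ldots,w_n$ of length $2n+2$ in $T\cup T^{-1}$ are carried by a rose with petal lengths $\ell_1,\ldots,\ell_n$.
\end{itemize}
\end{proposition}

We first choose the mirrors. Let $\nu_0,\ldots,\nu_n\in\R^n$ be the outer unit normals of a regular simplex. Their sum is zero and any $n$ of them are linearly independent. For $r\geq 0$, put $H_i(r)=\{x\in\R^n \ | \ \langle x,\nu_i\rangle=r\}$. Let $D(r)$ be the infimum of
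\begin{equation}\label{eq: length}
\sum_{i=0}^{n}\sqrt{1+|x_i-y_i|^2}\ +\ \sum_{i=1}^{n}|y_{i-1}-x_i|
\end{equation}
over all choices of points $x_i,y_i\in H_i(r)$, $0\leq i\leq n$.

\begin{lemma}\label{lemma: D}
The infimum $D(r)$ is attained, and every minimizer has $x_0=y_0$ and $x_n=y_n$. The function $D$ takes every value in $[n+1,\infty)$.
\end{lemma}
\begin{proof}
Suppose that (\ref{eq: length}) has value $L$. Then all the points $x_i,y_i$ lie within distance $L$ of $x_0$, so $|\langle x_0,\nu_i\rangle-r|\leq L$ for every $i$. As the $\nu_i$ span $\R^n$, the sublevel sets of (\ref{eq: length}) are compact and the infimum is attained. Summing over $i$ shows that $L\geq r$, so $D(r)\geq r$.

The points $x_0$ and $y_n$ each occur in only one term of (\ref{eq: length}). Hence a minimizer has $x_0=y_0$ and $x_n=y_n$.

Translating $x_i$ and $y_i$ by $(r'-r)\nu_i$ shows that $|D(r)-D(r')|\leq 2n|r-r'|$. So $D$ is continuous and unbounded, and $D(0)=n+1$.
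\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: block}]
For $1\leq k\leq n$, choose $r_k$ with $2D(r_k)=\ell_k$, and choose a minimizer of (\ref{eq: length}) for $r_k$. Move the hyperplanes $H_i(r_k)$ and this minimizer by an isometry of $\R^n$ that takes $x_0$ to the origin. Denote the resulting hyperplanes by $H_{k,i}$ and the resulting points by $x_{k,i},y_{k,i}$.

We are still free to rotate each of these $n$ configurations about the origin. We do so in such a way that any $n$ of the $n(n+1)$ hyperplanes $H_{k,i}$ have linearly independent normals. This is possible by induction on $k$. Indeed, $\mathrm{SO}(n)$ is connected and acts transitively on the subspaces of any given dimension. So each of the finitely many relevant determinants is a non-zero real analytic function of the $k$-th rotation, and a generic rotation makes all of them non-zero. It follows that any $n$ of the $H_{k,i}$ have a common point.

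Let the chamber $K\subseteq\R^n$ be a cube whose interior contains all these common points and all the points $x_{k,i},y_{k,i}$. Put
\[ T=\{a_{k,i},\,a'_{k,i} \ | \ 1\leq k\leq n,\ 0\leq i\leq n\}. \]
For $t=a_{k,i}$ or $t=a'_{k,i}$, define the mirror $K_t=K\cap H_{k,i}$. This is a convex polytope of dimension $n-1$. Form $Z$ by attaching to $K$ one tube $K_t\times[0,1]$ for each $t\in T$, where both ends are attached by the inclusion $K_t\subseteq K$.

By the gluing theorem $Z$ is non-positively curved, and it is a compact piecewise Euclidean complex of dimension $n$. Since $K$ and the $K_t$ are contractible, $Z$ is homotopy equivalent to a rose. Its fundamental group is free on $T$, where $t$ is represented by $\{x\}\times[0,1]$ for any $x\in K_t$. We always join base points by paths inside $K$.

The universal cover $\widetilde Z$ is a tree of spaces. It consists of convex chambers $gK$, for $g\in\pi_1(Z)$, and of convex strips $K_t\times[0,1]$ joining $gK$ to $gtK$. Call a segment in a strip vertical if its $K_t$-coordinate is constant. We will use the following observation.
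\begin{itemize}
\item[$(\ast)$] Two vertical segments that leave the same point of a chamber into different strips together form a geodesic.
\end{itemize}
To see this, let the segments have lengths $s,s'<1$. A path between their far ends has to pass through the chamber. Considering the $[0,1]$-coordinates of the two strips, we see that its length is at least $s+s'$.

To prove (a), let $\tau\subseteq T$ have $n$ elements. The mirrors $K_t$ with $t\in\tau$ have a common point $x$. The loops $\{x\}\times[0,1]$ in the corresponding tubes form a rose with petals of length $1$. In $\widetilde Z$, the $2n$ ends of these petals at a lift of $x$ enter $2n$ different strips. By $(\ast)$, the rose is mapped to $Z$ by a local isometry.

To prove (b), put $v_k=a_{k,0}a_{k,1}\cdots a_{k,n}$. Let $\gamma_k$ be the path that, for $i=0,\ldots,n$, crosses the tube of $a_{k,i}$ in a straight line from $(x_{k,i},0)$ to $(y_{k,i},1)$, and that runs straight from $y_{k,i-1}$ to $x_{k,i}$ in $K$ between consecutive crossings. It has length $D(r_k)$, and it lifts to a path from $K$ to $v_kK$ in $\widetilde Z$.

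Every geodesic from a point of $K$ to a point of $v_kK$ crosses the same $n+1$ strips in the same order, and is straight in each strip and each chamber. Its length is therefore at least a value of (\ref{eq: length}) for the hyperplanes $H_{k,i}$, and so at least $D(r_k)$. Hence the lift of $\gamma_k$ is a geodesic. By Lemma \ref{lemma: D}, $\gamma_k$ starts vertically at the origin and ends vertically at $y_{k,n}$.

Define $v'_k$ and $\gamma'_k$ in the same way, using the tubes of the $a'_{k,i}$. The path $\gamma_k$ followed by the reverse of $\gamma'_k$ is a loop at the origin. It has length $2D(r_k)=\ell_k$ and represents the word $w_k=v_k(v'_k)^{-1}$, of length $2n+2$. By $(\ast)$ it is locally geodesic at the point where $\gamma_k$ and $\gamma'_k$ are joined. At the origin, the $2n$ ends of these $n$ loops are vertical and enter $2n$ different strips. By $(\ast)$ again, the loops define a local isometry from a rose to $Z$.
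\end{proof}

\section{A graph of free groups}
We now assemble the group $G_n$. Put
\[ c=n(2n+1)(2n+2) \qquad\mbox{and}\qquad M=4c^2+1. \]
Let $S=\{b_1,\ldots,b_n\}$ be a basis of a free group. For every $g\in S^{\leq M}$, introduce $2n$ new letters $p_{g,1},\ldots,p_{g,n},q_{g,1},\ldots,q_{g,n}$. Let $B$ be the free group on $S$ and all the new letters. We identify $B$ with the fundamental group of a rose $R$ in which the petals $b_i$ have length $1$ and all other petals have length $2n+2$. For $g\in S^{\leq M}$, define the positive word
\[ \widehat g=p_{g,1}\cdots p_{g,n}\ g\ q_{g,n}\cdots q_{g,1}, \]
and let $U\subseteq B$ be the finite set consisting of all the $p_{g,i}$, all the $q_{g,i}$ and all the $\widehat g$. Note that
\begin{equation}\label{eq: U}
\mbox{each $g\in S^{\leq M}$ is a product of $2n+1$ elements of $U\cup U^{-1}$.}
\end{equation}
The purpose of the new letters is to make every $n$-element subset of $U$ easy to realize by a rose.

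\begin{lemma}\label{lemma: subsets}
For every $V\subseteq U$ with $|V|=n$, there is a subset $C_V\subseteq B$ with $n$ elements such that
\begin{itemize}
\item[(1)] each element of $V$ is a product of at most $n$ elements of $C_V$;
\item[(2)] the elements of $C_V$ are carried in $R$ by a rose whose petals all have length at least $2n+2$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that $\widehat g\in V$. Then $V$ has only $n-1$ other elements. So there is a least $i$ with $p_{g,i}\notin V$ and a least $j$ with $q_{g,j}\notin V$, and these satisfy $(i-1)+(j-1)\leq n-1$. Put
\[ g_V=p_{g,i}\cdots p_{g,n}\ g\ q_{g,n}\cdots q_{g,j}. \]
Let $C_V$ be obtained from $V$ by replacing every $\widehat g\in V$ by $g_V$. Since
\[ \widehat g=p_{g,1}\cdots p_{g,i-1}\ g_V\ q_{g,j-1}\cdots q_{g,1}, \]
property (1) holds.

The elements of $C_V$ are positive words with pairwise distinct first letters and pairwise distinct last letters. Hence the corresponding loops in $R$ define a locally injective map from a rose to $R$. It is a local isometry once each petal is given the length of its image. Every element of $C_V$ involves one of the new letters, so these lengths are at least $2n+2$.
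\end{proof}

For each $V$ as in the lemma, let $R_V\to R$ be the rose that carries $C_V$. Apply Proposition \ref{prop: block} to the petal lengths of $R_V$. This gives a complex $Z_V$, a basis $T_V$ of its fundamental group, and a set $W_V$ of $n$ words that are carried by a local isometry $R_V\to Z_V$. Let $R_S\subseteq R$ be the rose formed by the petals $b_1,\ldots,b_n$.

\begin{definition}\rm The space $Y_n$ is obtained from the disjoint union of $R$ and all the $Z_V$ by attaching the following cylinders for every $V$:
\begin{itemize}
\item[(i)] one cylinder $R_V\times[0,1]$, along the maps $R_V\to R$ and $R_V\to Z_V$;
\item[(ii)] for every $n$-element subset $\tau\subseteq T_V$, one cylinder $R_S\times[0,1]$, along the inclusion $R_S\to R$ and a local isometry $R_S\to Z_V$ that carries $\tau$, as provided by Proposition \ref{prop: block}(a).
\end{itemize}
We put $G_n=\pi_1(Y_n)$.
\end{definition}

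\begin{proposition}\label{prop: Y}
The space $Y_n$ is a compact connected non-positively curved piecewise Euclidean complex of dimension $n$. It is homotopy equivalent to a finite $2$-complex, and $B$ embeds in $G_n$.
\end{proposition}
\begin{proof}
There are finitely many pieces, and the cylinders of type (i) connect them. All attaching maps are piecewise linear local isometries, so the gluing theorem applies. The $Z_V$ have dimension $n$ and the cylinders have dimension $2\leq n$. Replacing each $Z_V$ by a homotopy equivalent rose turns $Y_n$ into a finite $2$-complex without changing its homotopy type. The attaching maps are injective on fundamental groups, so $G_n$ is the fundamental group of a graph of free groups with $B$ as a vertex group.
\end{proof}

After choosing paths to the base point, we regard $T_V$ and $W_V$ as subsets of $G_n$. Each cylinder conjugates the petals at one of its ends simultaneously to the petals at the other end. Hence, in $G_n$,
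\begin{equation}\label{eq: conj1}
\mbox{the set $W_V$ is conjugate to $C_V$,}
\end{equation}
\begin{equation}\label{eq: conj2}
\mbox{every $n$-element subset of $T_V$ is conjugate to $S$.}
\end{equation}
These relations are all that is needed for the main result of this section.

\begin{theorem}\label{th: almost fixed}
If $G_n$ acts by isometries on a complete CAT(0) space $X$ with $\dim X<n$, then $\lambda(S)=0$.
\end{theorem}
\begin{proof}
Let $V\subseteq U$ have $n$ elements. By (\ref{eq: conj2}) and Corollary \ref{cor: helly}, we have $\lambda(T_V)=\lambda(S)$. The elements of $W_V$ are words of length $2n+2$ in $T_V\cup T_V^{-1}$, so (\ref{eq: conj1}) and (\ref{eq: words}) give
\[ \lambda(C_V)=\lambda(W_V)\leq (2n+2)\lambda(S). \]
By Lemma \ref{lemma: subsets}(1), it follows that $\lambda(V)\leq n(2n+2)\lambda(S)$. This holds for every $V$, so a second application of Corollary \ref{cor: helly} yields
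\[ \lambda(U)\leq n(2n+2)\lambda(S). \]
Combining this with (\ref{eq: U}) and Lemma \ref{lemma: growth}, we obtain
\[ \tfrac12\sqrt{M}\,\lambda(S)\leq\lambda(S^{\leq M})\leq(2n+1)\lambda(U)\leq c\,\lambda(S). \]
Since $\frac12\sqrt M>c$, we conclude that $\lambda(S)=0$.
\end{proof}

\section{Applications}
We can now compute both dimensions of $G_n$.

\begin{theorem}\label{th: main}
The group $G_n$ has a finite $2$-dimensional classifying space and acts geometrically on an $n$-dimensional piecewise Euclidean CAT(0) complex. It admits no proper action by semisimple isometries on a complete CAT(0) space of dimension less than $n$. In particular, $\gd(G_n)=2$ and $\dss(G_n)=n$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop: Y} and the Cartan--Hadamard theorem \cite[II.4.1]{BH}, the universal cover of $Y_n$ is an $n$-dimensional CAT(0) complex on which $G_n$ acts geometrically. So $Y_n$ is aspherical, and the $2$-complex of Proposition \ref{prop: Y} is a finite classifying space.

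Suppose that $G_n$ acts properly by semisimple isometries on a complete CAT(0) space of dimension less than $n$. By Theorem \ref{th: almost fixed}, the displacement function of $b_1$ has infimum $0$. As $b_1$ is semisimple, it fixes a point. This contradicts properness, because $b_1$ has infinite order. Hence $\dss(G_n)=n$.

Finally, a finitely generated free group acts geometrically on a tree and $n\geq 2$, so $G_n$ is not free. Therefore $\gd(G_n)=2$.
\end{proof}

Taking free products with free abelian groups gives the remaining pairs of dimensions.

\begin{corollary}\label{cor: pairs}
For $2\leq d\leq n$, the group $G=G_n\ast\Z^d$ is a torsion-free CAT(0) group with $\gd(G)=d$ and $\dss(G)=n$.
\end{corollary}
\begin{proof}
The wedge of $Y_n$ and a flat $d$-torus is a compact non-positively curved complex of dimension $n$ with fundamental group $G$. It is homotopy equivalent to a $d$-dimensional complex, so $\gd(G)\leq d$ and $\dss(G)\leq n$. Neither invariant increases on passing to a subgroup, so the subgroups $\Z^d$ and $G_n$ give the opposite inequalities.
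\end{proof}

The groups $G_n$ are not hyperbolic. Indeed, an element $t\in T_V$ lies in more than $n$ of the sets $\tau$. So two of the cylinders of type (ii) conjugate $t$ to the same $b_i$, and this produces a subgroup isomorphic to $\Z^2$. Moreover, the CAT(0) dimension can drop in a subgroup of finite index \cite{Bridson1}, and our lower bound does not address such subgroups. This leaves the following question.

\begin{question}\rm Are there hyperbolic CAT(0) groups of geometric dimension $2$ and arbitrarily large CAT(0) dimension? Is there, for every $n$, a CAT(0) group of geometric dimension $2$ all of whose finite index subgroups have CAT(0) dimension at least $n$?
\end{question}

\end{document}
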